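\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\title{{\bf Twisted sectors, currents and marginal fields in Segal's conformal field theories}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{rema}{Remark}[section]
\newtheorem{propo}[rema]{Proposition}
\newtheorem{theo}[rema]{Theorem}
\newtheorem{defi}[rema]{Definition}
\newtheorem{lemma}[rema]{Lemma}
\numberwithin{equation}{section}
\newcommand{\pf}{\noindent{\it Proof.}\hspace{2ex}}
\newcommand{\epfv}{\hspace{2em}$\Box$\vspace{1em}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{{\bf 1}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\fp}{\operatorname{f.p.}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}
\maketitle

\begin{abstract}
We study unitary conformal field theories in the sense of Segal with a unique vacuum and discrete spectrum. No rationality or finite generation is assumed. For every automorphism we construct the twisted sector, a unitary module for the Virasoro algebras and the invariant currents whose character is the modular transform of the trace of the automorphism. We then prove Noether's theorem: the automorphism group is a compact Lie group whose Lie algebra is the space of conserved currents. In particular, a theory without currents has only finitely many automorphisms. This confirms an expectation of Kontsevich and Soibelman. We also prove that if the amplitudes of a family of theories and their first derivatives grow at most exponentially with the area, then the derivative of the correlation functions is the integral of a field of weights $(1,1)$.
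\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

This paper determines the continuous symmetries of an arbitrary compact unitary two-dimensional conformal field theory and, under a growth condition, bounds its infinitesimal deformations.

In Segal's definition \cite{S}, a conformal field theory assigns to Riemann surfaces with boundary continuous maps between tensor powers of one topological vector space, compatibly with sewing. Huang \cite{H1}, \cite{H2} began the passage from vertex operator algebras to this definition, by completing a finitely-generated algebra so that genus-zero surfaces act continuously. Recent constructions include \cite{HT} and \cite{Mo} in genus zero, and \cite{GKRV} and \cite{BGKRX} for Liouville theory.

Much less is known about the structure of a general theory satisfying the axioms. The moduli space, the deformation theory and orbifolds all appear in Huang's list of open problems \cite{H3}. Kontsevich and Soibelman \cite[Section 2]{KS} formulated two expectations for theories with discrete spectrum. The first is that the symmetry group is a compact Lie group whose dimension is bounded by the number of currents. The second is that the number of deformation parameters is bounded by the number of fields of weights $(1,1)$, the {\it marginal} fields.

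Both statements ask one to produce a local field from data with no locality built in. An automorphism is only a unitary operator on the state space, and there is no Lagrangian to which Noether's argument could be applied (see \cite{HO} for this problem in general quantum field theory). Genus zero is not enough. The Heisenberg vertex operator algebra of rank $n\ge 2$ has the symmetry group $O(n)$, yet the zero modes of all its currents vanish on it.

The earlier results known to us need more structure or give less. For a finitely-generated vertex operator algebra, the automorphism group is algebraic \cite{DG}. Twisted modules were constructed in \cite{DLM} under the $C_{2}$-cofiniteness condition, which for simple unitary algebras is equivalent to rationality \cite{DRXZ}. For nets of operator algebras, the split property gives local implementations of symmetries \cite{BDL}, though not pointlike currents in general. Twisted sectors of completely rational nets are treated in \cite{Mu}. In the physics literature, the existence of twisted sectors is normally taken as part of the definition of a symmetry, as in \cite{LS}. The marginal field of a family of theories is obtained in \cite{KKMO} under the assumption that the theories are joined by conformal interfaces.

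To state our results, let $H$ be the state space of a theory in the sense of Definition \ref{cft}, and let $H^{h,\bar h}$ be the subspace of weights $(h,\bar h)$. Let $G$ be the automorphism group. We prove that every $g\in G$ has a twisted sector $H_{g}$ (Theorem \ref{twisted}). Our main result (Theorem \ref{noether}) is that $G$ is a compact Lie group and that
$$\operatorname{Lie}(G)\otimes\C\cong H^{1,0}\oplus H^{0,1},$$
where a current acts by its zero mode. These two theorems use nothing beyond the axioms. For the second expectation we prove (Theorem \ref{marginal}) that the first variation of the correlation functions along a family of theories is, up to a change of basis, the regularized integral of one element of $H^{1,1}$. This theorem assumes an exponential bound on the amplitudes and their derivatives, which we have not been able to remove. We do not prove that a given marginal field can be integrated to a family.

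The method is to add handles and then let them degenerate. A line carrying $g$ which crosses a circle of reflection can be closed up on each side by a thin band. Reflection positivity in higher genus then gives positivity on the twisted torus. Applied to exterior powers, it shows that multiplicities are integers. This use of exterior powers is a familiar device; see \cite{CDMW} for a recent instance. If $g$ is close to $1$ but is not generated by currents, $H_{g}$ has one state too many near energy $1$. This is a form of the multiplet recombination used by physicists. For deformations, we join two copies of a torus by a lattice of thin necks, cut the result into cells, and remove the necks by a cluster expansion. Lattices of holes are used for a different purpose in \cite{BR}.

Section 1 contains the axioms. The twisted sectors are constructed in Section 2, and the automorphism group is determined in Section 3. Section 4 treats deformations.

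We use freely the basic formalism of two-dimensional conformal field theory, as in \cite{S} and \cite{G}. The field of a state $O$ at a point $x$ is written $O[x]$, and round brackets are used for modes. Tensor products of Hilbert spaces are completed.

\section{Conformal field theories and their automorphisms}

In this section we fix the axioms, insert automorphisms along curves, and show that currents act faithfully.

A {\it surface} is a compact oriented Riemannian $2$-manifold whose metric is a product near the boundary, with a base point on each boundary circle. Reversing the orientation of $\Sigma$ gives $\overline{\Sigma}$. Let $H$ be a Hilbert space with an antiunitary involution $\Theta$, and put $(u,v)=\langle\Theta u,v\rangle$.

\begin{defi}\label{cft}
{\rm A (compact unitary) {\it conformal field theory} of central charge $c$ assigns to each surface $\Sigma$ with $b$ boundary circles an {\it amplitude} $Z(\Sigma)\in H^{\otimes b}$, subject to the following conditions.
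\begin{enumerate}
\item Amplitudes are invariant under isometries preserving the orientation and base points. Disjoint union corresponds to tensor product. Sewing two boundary circles of equal length corresponds to contraction with $(\cdot,\cdot)$.
\item $Z(\overline{\Sigma})=\Theta^{\otimes b}Z(\Sigma)$.
\item If the metric is multiplied by $e^{2\sigma}$, with $\sigma$ locally constant near the boundary, the amplitude is multiplied by the {\it Weyl factor} $\exp\big(\frac{c}{24\pi}\int(|\nabla\sigma|^{2}+2K\sigma)\big)$, where $K$ is the curvature.
\item $H$ carries two commuting unitary representations $L(n)$, $\bar L(n)$ of the Virasoro algebra of central charge $c$, with $L(0),\bar L(0)\ge0$. Put $D=L(0)+\bar L(0)$ and $P=L(0)-\bar L(0)$. The cylinder of circumference $2\pi$, length $t$ and twist $\theta$ gives the operator $e^{-t(D-c/12)+i\theta P}$.
\item The kernel of $D$ is spanned by a unit vector $\one$, which is the amplitude of a fixed rotationally symmetric disk.
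\item The first variation of an amplitude under a change of conformal structure is given by the integral of the stress tensor $T=L(-2)\one$, $\bar T=\bar L(-2)\one$.
\end{enumerate}}
\end{defi}

The last condition refers to fields, which are defined as follows. Let $x$ be a point near which $\Sigma$ is flat, with a flat coordinate. Change the metric conformally so that the disk of radius $r$ about $x$ becomes the fixed disk, and divide by the Weyl factor. Replacing the amplitude $\one$ of this disk by $u\in H$ is called {\it inserting $u$ in the disk}. Inserting $u$ in a concentric disk of radius $r'<r$ is the same as inserting $(r'/r)^{D}u$ in the disk of radius $r$. For an eigenvector $O$ of $D$, the field $O[x]$ is the insertion of $r^{-D}O$. Correlation functions are real analytic away from the diagonals, and sewing gives convergent operator product expansions.

The operators $e^{-tD}$ are Hilbert--Schmidt, so the spectrum of $D$ is discrete with finite multiplicities. Its eigenvalues are called {\it dimensions}, and $3\delta$ will denote the least positive one. The eigenvalues of $P$ are integers, and $|P|\le D$.

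The {\it currents} are the elements of $\g=H^{1,0}\oplus H^{0,1}$. We recall their standard properties. The fields $T$ and $J\in H^{1,0}$ are holomorphic. On the cylinder with coordinate $w=x+iy$, $y\in\R/2\pi\Z$, they have the expansions
$$T[w]=\sum_{n}L(n)e^{-nw}-\frac{c}{24},\qquad J[w]=\sum_{n}J(n)e^{-nw}.$$
Their operator product expansions are equivalent to the Virasoro relations and
$$[L(m),J(n)]=-nJ(m+n),$$
$$[J(m),J'(n)]=[J,J'](m+n)+m\kappa(J,J')\delta_{m+n,0}.$$
Moreover $J(n)^{*}=J^{*}(-n)$ and $\kappa(J^{*},J)=\|J\|^{2}$. The same holds for $\bar T$ and $H^{0,1}$ with $\bar w$ in place of $w$, and the two sets of modes commute. The real Lie algebra $\g_{\R}=\{J\in\g\mid J^{*}=-J\}$ has an invariant inner product. So $\g_{\R}=\mathfrak{s}\oplus\z$, with $\mathfrak{s}$ semisimple and $\z$ the center.

An {\it automorphism} is a unitary operator $g$ on $H$ which commutes with $\Theta$ and the Virasoro operators and satisfies $g^{\otimes b}Z(\Sigma)=Z(\Sigma)$ for all $\Sigma$. In the strong topology, the automorphisms form a closed subgroup $G$ of the product of the unitary groups of the eigenspaces of $D$. Thus $G$ is compact and metrizable. By Cauchy's theorem, the sum of the operators $J(0)$ over the boundary circles annihilates every amplitude. Hence $e^{J(0)}\in G$ for $J\in\g_{\R}$.

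Fix $g\in G$. Let $\gamma$ be a union of disjoint co-oriented simple closed curves in $\Sigma$, avoiding the fields inserted in $\Sigma$. After a small isotopy the curves are analytic, and after a conformal change the metric is a product near them. Cut along $\gamma$, apply $g$ on the negative side of each curve, sew again and divide by the Weyl factor. We denote the result by $Z(\Sigma;\gamma)$.

\begin{lemma}\label{lines}
The amplitude $Z(\Sigma;\gamma)$ depends only on the isotopy class of $\gamma$. Suppose that $\gamma$ and $\gamma'$ are disjoint and together form the boundary of a subsurface $R$, with $\gamma$ co-oriented into $R$ and $\gamma'$ out of $R$. If all fields in $R$ are fixed by $g$, then $Z(\Sigma;\gamma)=Z(\Sigma;\gamma')$.
\end{lemma}
\pf
Since $g$ preserves $(\cdot,\cdot)$, applying $g$ outside $R$ along $\gamma$ is the same as applying $g^{-1}$ inside. The amplitude of $R$ with its fields is invariant under $g$, so this is the same as applying $g$ inside $R$ along $\gamma'$. This proves the second statement for any choices made in the definition. Two isotopic systems of curves are joined by a finite chain of systems, each disjoint from and parallel to the next. So the first statement follows from the second.
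\epfv

For $\ell>0$, let $\mathbb{T}_{\ell}=\C/(\ell\Z+2\pi i\Z)$. We call its circles of length $\ell$ {\it horizontal} and its circles of length $2\pi$ {\it vertical}.

\begin{propo}\label{faithful}
The map $J\mapsto J(0)$ is injective on $\g_{\R}$.
\end{propo}
\pf
Suppose that $J(0)=0$, and write $J=J'+J''$ with $J'\in H^{1,0}$ and $J''\in H^{0,1}$. If $J\ne0$, we may assume by symmetry that $J'\ne0$. Then $\kappa=\kappa(J',J')\neq0$. The normalized two-point functions on $\mathbb{T}_{\ell}$ are
$$\langle J'[w]J'[0]\rangle=\sum_{n\in\Z}\frac{\kappa}{4\sinh^{2}((w+n\ell)/2)}+c'_{\ell},\qquad \langle J''[w]J'[0]\rangle=c''_{\ell},$$
since a holomorphic or antiholomorphic function on a torus is constant. Averaging over vertical circles shows that $c'_{\ell}$ and $c''_{\ell}$ are the expectations of $J'(0)^{2}$ and $J''(0)J'(0)$ in the state $e^{-\ell D}/\tr e^{-\ell D}$. Zero modes annihilate $\one$, so both constants are $O(e^{-\delta\ell})$.

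The integral of $J'[w]\,dw-J''[w]\,d\bar w$ over the horizontal circle $y=\pi$ is a multiple of the operator $J(0)$ on that circle, so it vanishes. On the other hand, its correlation with $J'[0]$ is
$$-\kappa\int_{\R}\frac{dx}{4\cosh^{2}(x/2)}+\ell(c'_{\ell}-c''_{\ell}),$$
which tends to $-\kappa$ as $\ell\to\infty$. This is a contradiction.
\epfv

\section{Reflection positivity and the twisted sectors}

In this section we fix $g\in G$. We show that the torus with $g$ inserted along a horizontal circle is a trace over a Hilbert space attached to the vertical circle.

Consider the fields $T$, $\bar T$ and the currents fixed by $g$. Let $U$ be the enveloping algebra of the Lie algebra of their modes, with the central elements set equal to their values on $H$. It is a $*$-algebra, graded by $U_{n}=\{X\mid[D,X]=nX\}$.

Insert $g$ along a horizontal circle of $\mathbb{T}_{\ell}$. By Lemma \ref{lines}, correlation functions of the above fields do not depend on the position of this circle. The circle can be moved away from any given small disk. So these functions are single-valued and holomorphic or antiholomorphic, and they have the usual singularities. Condition 6 of Definition \ref{cft} also remains valid, since any variation of the conformal structure is a sum of variations supported in small disks.

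Let $X$ be a word in the modes. Represent each letter by its Fourier integral over a vertical circle, with the circles in $-\ell/2<x<\ell/2$ and with $x$ increasing as the word is read from right to left. Let $\tau_{\ell}(X)=\tau^{g}_{\ell}(X)$ be $e^{-c\ell/12}$ times the resulting correlation function. By the operator product expansions, $\tau_{\ell}$ is a linear functional on $U$. Moving a circle once around the torus gives
\begin{equation}\label{kms}
\tau_{\ell}(YX)=e^{n\ell}\tau_{\ell}(XY),\qquad X\in U_{n},\ Y\in U.
\end{equation}
In particular $\tau_{\ell}$ vanishes on $U_{n}$ for $n\ne0$. Condition 6 gives
\begin{equation}\label{heat}
\frac{d}{d\ell}\tau_{\ell}(X)=-\tau_{\ell}(DX).
\end{equation}
Cutting along a horizontal circle and rescaling, we find
\begin{equation}\label{char}
e^{c\ell/12}\tau_{\ell}(1)=\tr_{H}g\,e^{-\beta(D-c/12)},\qquad\beta=4\pi^{2}/\ell.
\end{equation}
For $g=1$ we have $\tau_{\ell}(X)=\tr_{H}Xe^{-\ell D}$. Hence, for every $g$,
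\begin{equation}\label{dom}
|\tau^{g}_{\ell}(1)|\le\tr_{H}e^{-\ell D}.
\end{equation}

Let $\A$ be the span of the symbols $Xf(\mathsf{D})$, where $X\in U$ and $f(\Delta)=e^{-t\Delta}$ for some $t>0$. It is a $*$-algebra under the rule $f(\mathsf{D})X=Xf(\mathsf{D}+n)$ for $X\in U_{n}$. By (\ref{kms}), the formula $\tau(Xe^{-t\mathsf{D}})=\tau_{t}(X)$ defines a trace on $\A$. An element of $\A$ is a linear combination of cylinders containing fields. Multiplication is concatenation, $*$ is reflection, and $\tau$ closes a cylinder to a twisted torus.

For $k\ge1$ we define a sesquilinear form on $\A^{\otimes k}\otimes\C[S_{k}]$. Regard $(\alpha_{1},\dots,\alpha_{k};\sigma)$ as $k$ cylinders, the $l$-th running from a circle $A_{l}$ to a circle $B_{\sigma(l)}$. To pair two such objects, sew one to the mirror image of the other along all the $A_{l}$ and $B_{l}$, and take the product of the values of $\tau$ on the resulting tori. If $\tau$ were the trace on a Hilbert space $K$, this would be the Hilbert--Schmidt inner product of the operators $\sigma\circ(\alpha_{1}\otimes\cdots\otimes\alpha_{k})$ on $K^{\otimes k}$.

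\begin{propo}\label{positive}
This form is positive semidefinite for every $k$.
\end{propo}
\pf
Let $\Sigma_{1},\dots,\Sigma_{r}$ be unions of $k$ cylinders as above. By passing to Riemann sums, we may assume that their fields are inserted at points with $y\ne0,\pi$. The factors $e^{-c\ell/12}$ are multiplicative in the lengths and do not affect positivity. So we must show that the matrix of twisted amplitudes of the unions of tori $\Sigma_{i}\cup\overline{\Sigma}_{j}$ is positive semidefinite.

Let $u_{l}$ and $u'_{l}$ be the translates of $w$ centered at the points $y=0$ of $A_{l}$ and $B_{l}$. Near these points $\Sigma_{i}$ is given by $\operatorname{Re}u_{l}\ge0$ and $\operatorname{Re}u'_{l}\le0$. For small $\epsilon$, remove the half-disks $|u_{l}|<\epsilon$ and $|u'_{l}|<\epsilon$, and sew the two semicircles by
\begin{equation}\label{plumb}
u_{l}u'_{l}=-\epsilon^{2}.
\end{equation}
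This attaches a band joining $A_{l}$ to $B_{l}$. The resulting Riemann surface $\Sigma^{\epsilon}_{i}$ has $k$ analytic boundary circles, and a neighborhood of its boundary does not depend on $i$. We change the metric in this neighborhood, in the same way for all $i$, to make it smooth and a product near the boundary.

The map (\ref{plumb}) preserves the sign of the imaginary part. So the lines $y=0$ in $\Sigma_{i}$ close up through the bands to a system $\gamma_{i}$ of disjoint closed curves in the interior of $\Sigma^{\epsilon}_{i}$, co-oriented by increasing $y$. Put
$$\Psi_{i}=Z(\Sigma^{\epsilon}_{i};\gamma_{i})\in H^{\otimes k}.$$
Since $g$ commutes with $\Theta$, the inner product $\langle\Psi_{j},\Psi_{i}\rangle$ is the amplitude of the closed surface $\Sigma^{\epsilon}_{i}\cup\overline{\Sigma^{\epsilon}_{j}}$ with $g$ inserted along $\gamma_{i}$ and the mirror image of $\gamma_{j}$.

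This closed surface is the union of tori $\Sigma_{i}\cup\overline{\Sigma}_{j}$ with $k$ tubes attached by (\ref{plumb}). The two systems of curves divide each tube into an upper and a lower half. Let $R$ be the union of the upper halves and the strips $0\le y\le\pi$ in the tori. Its boundary consists of the two systems of curves and the horizontal circles $y=\pi$. By Lemma \ref{lines}, we may insert $g$ along these horizontal circles instead. They do not meet the tubes.

Now cut out disks of a fixed radius $\rho$ about the feet of each tube. Up to a rotation, the tube inserts in these disks the vector of $H\otimes H$ corresponding to the operator $(\epsilon/\rho)^{2D}$. As $\epsilon\to0$ this vector tends in norm to $\one\otimes\one$. The Weyl factor $W_{\epsilon}>0$ relating the two descriptions is an integral over the region where the metric was changed, so it does not depend on $i$ or $j$. Thus the matrix in question is the limit of the positive semidefinite matrices $W_{\epsilon}^{-1}\langle\Psi_{j},\Psi_{i}\rangle$.
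\epfv

We shall use two published results. The first is Widder's theorem \cite{W}: a continuous function $f$ on $(0,\infty)$ for which all matrices $(f(t_{i}+t_{j}))$ are positive semidefinite is the Laplace transform of a positive measure on $\R$. The second is the theorem on pseudocharacters \cite{P}, \cite{R}. Let $\tau$ be a trace on a unital complex algebra with $\tau(1)=m$, a nonnegative integer. Suppose that
\begin{equation}\label{frob}
\sum_{\sigma\in S_{m+1}}\operatorname{sgn}(\sigma)\prod_{(i_{1}\cdots i_{s})}\tau(\alpha_{i_{1}}\cdots\alpha_{i_{s}})=0
\end{equation}
for all $\alpha_{1},\dots,\alpha_{m+1}$, the product being over the cycles of $\sigma$. Then $\tau$ is the trace of a semisimple representation of dimension $m$, unique up to isomorphism.

\begin{theo}\label{twisted}
For every $g\in G$ there is a nonzero unitary $U$-module $H_{g}$, on which $D$ has nonnegative discrete spectrum with finite multiplicities, such that
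$$\tau^{g}_{\ell}(X)=\tr_{H_{g}}Xe^{-\ell D}$$
for all $X\in U$ and $\ell>0$. In particular,
$$\tr_{H}g\,e^{-\frac{4\pi^{2}}{\ell}(D-c/12)}=\tr_{H_{g}}e^{-\ell(D-c/12)}.$$
\end{theo}
\pf
Let $X\in U$ be homogeneous. Apply Proposition \ref{positive} with $k=1$ to linear combinations of the $Xe^{-t\mathsf{D}}$. By Widder's theorem, $\tau_{\ell}(X^{*}X)$ is the Laplace transform of a positive measure. By polarization, each $Y\in U_{0}$ determines a complex measure $\mu_{Y}$ with
$$\tau_{\ell}(Y)=\int e^{-\ell\Delta}\,d\mu_{Y}(\Delta).$$
Put $\mu=\mu_{1}$. By (\ref{dom}), $\mu$ is supported in $[0,\infty)$. The Cauchy--Schwarz inequality $|\mu_{Y}(I)|^{2}\le\mu(I)\mu_{Y^{*}Y}(I)$ shows that $\mu_{Y}$ is absolutely continuous with respect to $\mu$.

Enlarge $\A$ by allowing $f$ to be any bounded Borel function of compact support. Put $\tau(Yf(\mathsf{D}))=\int f\,d\mu_{Y}$ for $Y\in U_{0}$, and let $\tau$ vanish in the other degrees. On any half-line $[-M,\infty)$, such functions are reached from the linear combinations of exponentials by repeated pointwise limits dominated by multiples of $e^{-\Delta}$. So $\tau$ is still a trace, and Proposition \ref{positive} still holds.

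Let $I$ be a bounded interval, $p=1_{I}(\mathsf{D})$ and $m=\mu(I)$. The squared norm of $\sum_{\sigma}\operatorname{sgn}(\sigma)(p,\dots,p;\sigma)$ is
$$k!\,m(m-1)\cdots(m-k+1).$$
This is nonnegative for all $k$, so $m$ is an integer. Hence $\mu$ is a locally finite sum of point masses with integer weights. For $k=m+1$ the norm is zero. The vector is then orthogonal to every $(\alpha_{1},\dots,\alpha_{m+1};1)$, which gives (\ref{frob}) on the algebra $p\A p$.

Take $I=[0,N]$ and write $p_{N}$ for $p$. We obtain a semisimple representation $K_{N}$ of $p_{N}\A p_{N}$ with trace $\tau$. Its kernel is the radical of the form $\tau(\alpha\alpha')$. The quotient by this kernel is a finite-dimensional $*$-algebra with a faithful positive trace, so it is a $C^{*}$-algebra. We may therefore take $K_{N}$ to be a $*$-representation. For $N<N'$, uniqueness identifies $K_{N}$ with $p_{N}K_{N'}$. Let $H_{g}$ be the union of the $K_{N}$.

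For $X\in U_{n}$ and $N'\ge N+|n|$, the difference $Xp_{N}-p_{N'}Xp_{N}$ lies in the radical, because the measures vanish on $(-\infty,0)$. So letting $X$ act on $K_{N}$ by $p_{N'}Xp_{N}$ makes $H_{g}$ a unitary $U$-module. By (\ref{heat}) we have $d\mu_{DY}=\Delta\,d\mu_{Y}$, so $D\in U$ acts as $\mathsf{D}$. The trace formula follows. Finally, the right-hand side of (\ref{char}) is nonzero for large $\beta$, so $H_{g}\ne0$.
\epfv

As in any unitary Virasoro module of positive energy, $L(0)$ and $\bar L(0)$ are nonnegative on $H_{g}$.

\section{The automorphism group and the currents}

In this section we study $H_{g}$ for $g$ near $1$ and prove the main theorem.

Let $e(g)\ge0$ be the least eigenvalue of $D$ on $H_{g}$. For fixed positions of the fields, a twisted correlation function has the form $\tr(gB)$ with $B$ of trace class. It is therefore continuous in $g$, and bounded uniformly in $g$ and locally uniformly in the positions. So $\tau^{g}_{\ell}(1)$ and $\tau^{g}_{\ell}(P^{2})$ are continuous in $g$. By the continuity theorem for Laplace transforms, the positive measures $\mu$ and $\mu_{P^{2}}$ depend weakly continuously on $g$.

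Since $\mu$ has integer weights, $e$ is a continuous function on $G$. Moreover, there is a neighborhood $\mathcal{N}$ of $1$ on which $e(g)<\delta$, this eigenvalue is simple, and all other eigenvalues exceed $2\delta$.

\begin{propo}\label{gap}
If $g\ne1$, then $e(g)>0$.
\end{propo}
\pf
Suppose that $e(g)=0$. Put $\rho=e^{-\beta D}/\tr_{H}e^{-\beta D}$, with $\beta=4\pi^{2}/\ell$. By (\ref{char}), $\tr(g\rho)=\tau^{g}_{\ell}(1)/\tau^{1}_{\ell}(1)$. As $\ell\to\infty$ this tends to the multiplicity of $0$ in $H_{g}$, which is at least $1$. Since $|\tr(g\rho)|\le1$, the limit is $1$. So, in the Schatten norm,
\begin{equation}\label{small}
\|(g-1)\rho^{1/4}\|_{4}^{4}\le8\big(1-\operatorname{Re}\tr(g\rho)\big)\longrightarrow0.
\end{equation}

Choose an eigenvector $O$ of $D$ with $gO=\zeta O$ and $\zeta\ne1$. Let $O'$ be any eigenvector of $D$. Cut $\mathbb{T}_{\ell}$ into four horizontal strips of height $\pi/2$. Insert $O$ at a fixed point of the first strip and $O'$ at a fixed point of the third. Let $B_{1},\dots,B_{4}$ be the operators of the strips, each divided by $Z(\mathbb{T}_{\ell})^{1/4}$. Then $B_{2}=B_{4}=\rho^{1/4}$ and $gB_{1}g^{-1}=\zeta B_{1}$.

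Cutting along a vertical circle shows that normalized untwisted correlation functions on $\mathbb{T}_{\ell}$ converge, as $\ell\to\infty$, to those on the infinite cylinder. The numbers $\|B_{1}\|_{4}^{4}$ and $\|B_{3}\|_{4}^{4}$ are four-point functions of this kind, so they are bounded. Also $\tr(B_{1}B_{2}B_{3}B_{4})$ tends to the two-point function $b$ of $O$ and $O'$ on the cylinder. By (\ref{small}) and H\"older's inequality, both sides of
$$\tr(B_{1}B_{2}B_{3}B_{4}g)=\zeta\tr(B_{1}gB_{2}B_{3}B_{4})$$
converge, and the limit reads $b=\zeta b$. Hence $b=0$.

This holds for an open set of positions, so by analyticity $O$ has vanishing two-point function with every field. But the correlation of $O$ with its mirror image in a vertical circle is the squared norm of a nonzero vector. This is a contradiction.
\epfv

Let $G'\subset G$ be the subgroup fixing every current. It contains $e^{J(0)}$ for $J\in\z$. For $g\in G'\cap\mathcal{N}$, all currents act on $H_{g}$, and the lowest eigenspace of $D$ is a line. Let $\nu_{J}(g)$ be the eigenvalue of $J(0)$ on this line. It is zero for $J\in\mathfrak{s}$.

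\begin{propo}\label{vary}
Let $g\in G'\cap\mathcal{N}$, and let $J\in\z$ lie in $H^{1,0}$ or in $H^{0,1}$. Put $g_{s}=ge^{sJ(0)}$. Then $e(g_{s})$ is differentiable at $s=0$, with derivative $\pm\nu_{J}(g)/2\pi i$.
\end{propo}
\pf
Differentiating (\ref{char}) in $s$ inserts $\pm\frac{1}{2\pi i}\int J[w]\,dx$ along a horizontal circle. The twisted one-point function of $J$ is holomorphic or antiholomorphic on the torus, and hence constant. So it equals its average over a vertical circle. This gives
$$\frac{d}{ds}\Big(-\frac{1}{\ell}\log\tau^{g_{s}}_{\ell}(1)\Big)=\pm\frac{1}{2\pi i}\,\frac{\tau^{g_{s}}_{\ell}(J(0))}{\tau^{g_{s}}_{\ell}(1)}.$$
As $\ell\to\infty$, the function being differentiated tends to $e(g_{s})$. By the Cauchy--Schwarz inequality, the states above the lowest one contribute to the numerator at most
$$e^{-2\delta(\ell-1)}\,\tau_{1}^{g_{s}}(1)^{1/2}\,\tau^{g_{s}}_{1}(J(0)^{*}J(0))^{1/2},$$
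and similarly to the denominator. The last two factors are bounded in $s$, and the denominator is at least $e^{-\delta\ell}$. So the quotient tends to $\nu_{J}(g_{s})$ uniformly for small $s$, and we may differentiate the limit.
\epfv

\begin{propo}\label{key}
Suppose that $g_{n}\in G'$ and $g_{n}\to1$. Then for large $n$ we have $g_{n}=e^{-J_{n}(0)}$, with $J_{n}\in\z$ and $J_{n}\to0$.
\end{propo}
\pf
By Proposition \ref{faithful}, there is a closed ball $\mathcal{B}$ about $0$ in $\z$ such that $e^{J(0)}\ne1$ for $0\ne J\in\mathcal{B}$. Let $J_{n}$ minimize $e(g_{n}e^{J(0)})$ over $\mathcal{B}$. The minimum is at most $e(g_{n})$, which tends to $0$. So any limit point $J$ of the $J_{n}$ satisfies $e(e^{J(0)})=0$, and $J=0$ by Proposition \ref{gap}. Thus $J_{n}\to0$ and $h_{n}=g_{n}e^{J_{n}(0)}\to1$.

For large $n$ the minimum is attained in the interior of $\mathcal{B}$. By Proposition \ref{vary}, the lowest unit vector $v_{n}$ of $H_{h_{n}}$ is annihilated by $J(0)$ for all $J\in\g$. It is also annihilated by all positive modes.

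We claim that $h_{n}=1$ for large $n$. Otherwise we may pass to a subsequence with $h_{n}\ne1$. Then $e_{n}=e(h_{n})>0$ by Proposition \ref{gap}. So the eigenvalue of $L(0)$ or of $\bar L(0)$ on $v_{n}$ is positive; say the former. The commutation relations give, for $J\in\g$,
$$\|J(-1)v_{n}\|^{2}=\|J\|^{2},\qquad\langle L(-1)v_{n},J(-1)v_{n}\rangle=0,$$
$$\|L(-1)v_{n}\|^{2}=2\langle v_{n},L(0)v_{n}\rangle>0.$$
These vectors therefore span a space of dimension $\dim\g+1$. On this space $D=1+e_{n}$ and $|P|\ge1-e_{n}$.

Let $I$ be a closed interval with $1$ in its interior which contains no other eigenvalue of $D$ on $H$. For $h_{n}$ and large $n$ we get
$$\mu_{P^{2}}(I)\ge(\dim\g+1)(1-e_{n})^{2}.$$
On $H$, the states with $D=1$ have $P\in\{0,\pm1\}$, and those with $P=\pm1$ are exactly the currents. So for the identity automorphism $\mu_{P^{2}}(I)=\dim\g$. Since $e_{n}\to0$, this contradicts weak continuity.
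\epfv

\begin{theo}\label{noether}
The automorphism group $G$ of a conformal field theory is a compact Lie group, and $J\mapsto J(0)$ is an isomorphism from $\g_{\R}$ onto its Lie algebra. Every continuous one-parameter group of automorphisms is $e^{tJ(0)}$ for a unique $J\in\g_{\R}$. The subgroup generated by these one-parameter groups has finite index. In particular, if $H^{1,0}=H^{0,1}=0$, then $G$ is finite.
\end{theo}
\pf
The group $G$ acts on $\g_{\R}$ by Lie algebra automorphisms, with $gJ(0)g^{-1}=(gJ)(0)$. By Proposition \ref{faithful}, the weights of $\z$ on the states of dimension at most $N$ span the dual of $\z$ when $N$ is large. They form a finite set which $G$ permutes. So an open subgroup of $G$ acts trivially on $\z$. An automorphism of $\mathfrak{s}$ close to the identity is $e^{\operatorname{ad}J}$ with $J\in\mathfrak{s}$ small.

Hence any sequence $g_{n}\to1$ in $G$ can be written, for large $n$, as $g_{n}=g'_{n}e^{J'_{n}(0)}$, with $J'_{n}\in\mathfrak{s}$, $J'_{n}\to0$ and $g'_{n}\in G'$. By Proposition \ref{key}, $g_{n}=e^{J''_{n}(0)}$ for large $n$, with $J''_{n}\in\g_{\R}$ and $J''_{n}\to0$.

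Thus $J\mapsto e^{J(0)}$ maps every neighborhood of $0$ in $\g_{\R}$ onto a neighborhood of $1$ in $G$. By Proposition \ref{faithful} it is injective near $0$, so it is a local homeomorphism. Let $\tilde G$ be the simply connected Lie group with Lie algebra $\g_{\R}$. The zero modes integrate, on each eigenspace of $D$, to a continuous homomorphism $\tilde G\to G$, which is then a local isomorphism. Its image is an open subgroup, and has finite index since $G$ is compact. All the assertions follow.
\epfv

\section{Deformations and marginal fields}

In this section we show that a first-order deformation satisfying a growth condition is the integral of a marginal field. The results of Sections 2 and 3 are not used.

Call a surface {\it tame} if its metric is a product within distance $1$ of the boundary, and its double has curvature in $[-1,1]$ and injectivity radius at least $1$. Let $Z_{\lambda}$, for $\lambda$ near $0$, be theories on the same $(H,\Theta)$. Assume that the central charge and every amplitude are differentiable at $\lambda=0$. A dot denotes the derivative at $0$, and objects without a subscript $\lambda$ refer to $\lambda=0$. We call the family {\it extensive} if there is a constant $A$ such that
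\begin{equation}\label{ext}
\|Z(\Sigma)\|+\|\dot Z(\Sigma)\|\le e^{A\operatorname{area}(\Sigma)}
\end{equation}
for every tame $\Sigma$. This is only a bound on size, and it does not refer to any field. We assume it from now on.

The cylinder operators are differentiable in $\lambda$. For a twist that is an irrational multiple of $\pi$, their eigenspaces at $\lambda=0$ are the $H^{h,\bar h}$. The corresponding Riesz projections $\Pi_{\lambda}$ are differentiable. For $O\in H^{h,\bar h}$ we put $O_{\lambda}=\Pi_{\lambda}O$. It has the same eigenvalue of $P_{\lambda}$ for all small $\lambda$.

Suppose that $F(x)$ is a correlation function of a field at $x$ with fields at $x_{1},\dots,x_{n}$. By the operator product expansion, its integral over $|x-x_{j}|>\epsilon$ is a finite combination of negative powers of $\epsilon$, $\log\epsilon$ and a constant, up to $o(1)$. The constant is denoted $\fp\int F$. Such regularized integrals are standard in conformal perturbation theory; see \cite{RSZ}.

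Let $\mathbb{T}=\C/R(\Z+i\Z)$, with $R$ a positive integer. We work on the two {\it sheets} $\mathbb{T}\sqcup\overline{\mathbb{T}}$. A vector of $\HH=H\otimes H$ is inserted at a point by inserting its two factors at that point of the two sheets. Let $\HH_{\Delta}$ be the subspace of total dimension $\Delta$.

Fix a basis of each $H^{h,\bar h}$. A {\it configuration} $X$ consists of $R$, distinct points $x_{1},\dots,x_{n}\in\mathbb{T}$ with dyadic rational coordinates, and basis vectors $O_{j}$ of dimensions $\Delta_{j}$. Let $\{X\}_{\lambda}$ be the amplitude of the two sheets with $O_{j,\lambda}\otimes\one_{\lambda}$ inserted at $x_{j}$.

\subsection*{Cutting into cells}

Tile $\mathbb{T}$ by squares of side $a=2^{-k}$ centered at $a(\Z+i\Z)$. For large $k$, the $x_{j}$ are centers of distinct squares. In this subsection lengths are measured in units of $a$.

Remove from both sheets the disk of radius $t$ about a vertex, and sew the sheets along the two circles. We call this a {\it neck}. Up to a Weyl factor, it inserts in the disks of radius $1/8$ the vector of $\HH$ corresponding to the operator $(8t)^{2D_{\lambda}}$. Fix $\Delta_{*}>0$. By the Vandermonde determinant, there are $b_{0},\dots,b_{M}$ with $\sum_{i}b_{i}4^{-i\Delta}=\delta_{\Delta,0}$ for all dimensions $\Delta\le\Delta_{*}$. For $q\le1/16$, put $q_{i}=2^{-i}q$ and define $E_{\lambda}\in\HH$ by
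\begin{equation}\label{unit}
\one_{\lambda}\otimes\one_{\lambda}=\sum_{i}b_{i}(8q_{i})^{2D_{\lambda}}+E_{\lambda}.
\end{equation}
Then $E_{\lambda}$ is differentiable, and $\|E\|\le C_{*}q^{2\Delta_{*}}$ with $C_{*}$ independent of $q$. We take $q\le2^{-M}$ and put $\Lambda=\log(1/q)$.

Insert (\ref{unit}) at every vertex and expand. In each term, a vertex is either {\it good} of some type $i$ and carries a neck, or is {\it bad} and carries $E_{\lambda}$. Remove from both sheets the disks of radius $1/8$ about the bad vertices and the $x_{j}$.

If an edge joins two good vertices, its two copies form a closed curve, which we call a {\it seam}. Distinct seams are disjoint. Two squares with a common bad vertex are declared equivalent, and a {\it cell} is the union of the two copies of the squares in an equivalence class. Different cells meet only along seams. A cell with $n>1$ squares has at least $n/4$ bad vertices.

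We need a metric which is a product near the seams. For a seam, let $p,p'$ be the two points which are inverse to each other in both neck circles, and put $w=\log\frac{z-p}{z-p'}$. The metric $|dw|$ is flat and is invariant under both inversions, and the edge is the line $\operatorname{Im}w=\pi$. We use $|dw|$ where $|\operatorname{Im}w-\pi|<1/10$. Elsewhere we use $|dz|/|z-v|$ near the center $v$ of each removed disk, and $|dz|$ away from these disks. We patch them with fixed cutoff functions of $\operatorname{Im}w$ and $|z-v|$.

The resulting metric is smooth across the necks. In a given square it depends only on the types of the corners and on whether the square contains some $x_{j}$. Its density is comparable to the inverse of the distance to the centers of the removed disks, with scale-invariant bounds on its derivatives. So, after multiplication by an absolute constant, a cell with $n$ squares is tame and has area $O(n\Lambda)$.

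The Weyl factor relating this metric to the flat sheets is an integral of a local density. It therefore has the form $\exp(c_{\lambda}\sum_{Q}s_{Q})$, where $s_{Q}=O(\Lambda)$ depends only on the same data for the square $Q$. Divide the amplitude of each cell by its share of this factor. Contract it with the vectors $E_{\lambda}$ and $(a/8)^{-D_{\lambda}}O_{j,\lambda}\otimes\one_{\lambda}$ which it contains. Then $\{X\}_{\lambda}$ is a finite sum, with coefficients $\prod b_{i}$, of contractions of these cell tensors along seams.

Differentiate by the Leibniz rule. A {\it marked cell} $C$ is a cell together with the types of the corners of its squares, and $|C|$ is its number of squares. Whether $C$ occurs in a term depends only on the types of those corners. So, after collecting the terms in which $C$ is differentiated, we can sum over the types of all other vertices. By (\ref{unit}) this removes their necks. We obtain
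\begin{equation}\label{cells}
\frac{d}{d\lambda}\Big|_{0}\{X\}_{\lambda}=\sum_{C}t_{C}(X).
\end{equation}
Here $t_{C}(X)$ is the contraction of the derivative of the tensor of $C$ with the undeformed amplitude of its complement, multiplied by the $b_{i}$ of its good vertices. The complement has necks only at the corners of $C$.

Choose a base square in each $C$, equivariantly under translations, and let $x_{C}$ be its center.

\begin{propo}\label{tails}
One can choose $\Delta_{*}$ and $q$ so that the following hold for small $a$.
\begin{enumerate}
\item $\sum_{|C|=n}|t_{C}(X)|\le a^{-B}e^{-n}$, with $B$ depending only on $X$.
\item Suppose that the disk of radius $4|C|$ about $x_{C}$ is embedded and is at distance at least $1$ from the $x_{j}$. Then $t_{C}(X)$ is obtained by inserting in it a vector $\Phi_{C}\in\HH$ which depends only on the translation class of $C$. The sum of $\|\Phi_{C}\|$ over the classes with $|C|=n$ is $O(e^{-n})$.
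\item Suppose that $C$ lies within distance $\frac{5}{2}a^{-1/2}$ of $x_{j}$. Then $t_{C}(X)$ is obtained by replacing $O_{j}$ with a vector $\Psi_{C}(O_{j})\in\HH$ inserted in the disk of radius $3a^{-1/2}$ about $x_{j}$. This vector depends only on $a$, $O_{j}$ and the position of $C$ relative to $x_{j}$. We have $\sum_{C}\|\Psi_{C}(O_{j})\|\le a^{-B}$, with $B$ depending only on $O_{j}$.
\end{enumerate}
\end{propo}
\pf
The vectors $\Phi_{C}$ and $\Psi_{C}$ are obtained by restricting the complement of $C$ to the indicated disks on the two sheets. Let $n=|C|>1$, and let $b\ge n/4$ be the number of bad vertices of $C$. By (\ref{ext}), the derivative of the tensor of $C$ has norm at most
$$C_{q}\,e^{A_{1}\Lambda n}(C_{*}q^{2\Delta_{*}})^{b-1},$$
where $A_{1}$ does not depend on $q$ or $\Delta_{*}$. The exponent $b-1$ allows for the derivative falling on one $E_{\lambda}$. Each $O_{j}$, whether in $C$ or not, contributes a further factor $O(a^{-\Delta_{j}-1})$.

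Give the complement of $C$ a metric as above, with density comparable to the inverse of the distance to the corners of $C$ and the relevant $x_{j}$. It is tame after the same rescaling. Since $C$ is connected, the set of points at distance between $2^{m}$ and $2^{m+1}$ from $C$ contributes $O(1+2^{-m}n)$ to the area. So the area is $O(n\Lambda)$ in case 2, and $O(n\Lambda+\log(1/a))$ in cases 1 and 3. The logarithm of the Weyl factor is bounded by a multiple of the area. Enlarging $A_{1}$, we see from (\ref{ext}) that the complement contributes at most $e^{A_{1}\Lambda n}$, times a power of $1/a$ in cases 1 and 3.

The number of connected sets of $n$ squares containing a given square is at most exponential in $n$. The sum of $\prod|b_{i}|$ over the types is at most $(1+\sum|b_{i}|)^{4n}$. Up to the powers of $1/a$ and a constant, each sum over $|C|=n$ is therefore at most
$$\big(C'_{*}\,q^{\Delta_{*}/2-2A_{1}}\big)^{n},$$
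with $C'_{*}$ independent of $q$. Take $\Delta_{*}>4A_{1}$, and then take $q$ small. Cells with one square only affect the constants.
\epfv

\subsection*{The continuum limit}

We return to the original unit of length. Suppose that $\xi$ assigns to each basis vector $O$ a vector $\xi(O)\in\HH$ of dimension at most $N(O)$, where the function $N(O)$ is fixed in the next proof. Let $\xi X$ denote the sum over $j$ of the configurations in which $O_{j}$ is replaced by $\xi(O_{j})$. We call $\{\xi X\}$ a {\it local term}.

\begin{propo}\label{limit}
There are $\Phi\in\HH_{2}$ and $\xi$ such that, for every configuration $X$,
$$\frac{d}{d\lambda}\Big|_{0}\{X\}_{\lambda}=\fp\int_{\mathbb{T}}\{\Phi[x]X\}\,d^{2}x+\{\xi X\}.$$
\end{propo}
\pf
Fix finitely many configurations, and let $a\to0$ in (\ref{cells}). By part 1 of Proposition \ref{tails}, the cells with $|C|>\log^{2}(1/a)$ contribute $o(1)$. We discard them. Put $r=a^{1/2}$. Let $\chi$ be a smooth radial function equal to $1$ on the unit disk and supported in the disk of radius $2$. Put $\chi_{j}(x)=\chi((x-x_{j})/r)$ and $\chi_{0}=1-\sum_{j\ge1}\chi_{j}$. We split $t_{C}(X)$ according to the weights $\chi_{j}(x_{C})$.

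For $j\ge1$, part 3 shows that the terms of weight $\chi_{j}$ replace $O_{j}$ by a vector of norm at most $a^{-B}$ in the disk of radius $3r$. Its components of dimension greater than $2B+1$ contribute $O(r^{2B+1}a^{-B})=o(1)$. Put $N(O_{j})=\max(2B+1,\Delta_{j}+2)$. These terms then add up to a local term and $o(1)$.

For the terms of weight $\chi_{0}$, define
$$\Phi_{\Delta}=\sum_{C}(4|C|)^{\Delta}(\Phi_{C})_{\Delta}\in\HH_{\Delta},$$
summing over translation classes. The series converges by part 2. In the disk of radius $r/2$ about $x_{C}$, the inserted vector is $(8|C|a/r)^{D}\Phi_{C}$. By (\ref{ext}), insertion in this disk is a functional whose norm is bounded by a fixed power of $1/r$. So for $N$ large, the components of dimension greater than $N$ contribute $o(1)$, even after summation over all $x_{C}$. What remains is, up to $o(1)$,
$$\sum_{\Delta\le N}a^{\Delta}\sum_{x}\chi_{0}(x)\{\Phi_{\Delta}[x]X\},$$
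where $x$ runs over the centers of the squares.

The summand is a smooth function on $\mathbb{T}$. Its derivatives of order $m$ are $O(r^{-B'-m})$, with $B'$ independent of $m$. So the sum over $x$ equals $a^{-2}$ times the integral, up to an error smaller than any power of $a$.

Next we remove $\chi_{0}$. Expand $\Phi_{\Delta}[x]O_{j}[x_{j}]$ in fields at $x_{j}$. A field of dimension $\Delta'$ contributes to $a^{\Delta-2}\fp\int\chi_{j}\{\Phi_{\Delta}[x]X\}$ a multiple of $r^{\Delta'-\Delta_{j}+\Delta-2}$, possibly with a factor $\log r$. The fields with $\Delta'>\Delta_{j}+2$ contribute $o(1)$ in total, and the others give a local term. We conclude that
$$\frac{d}{d\lambda}\Big|_{0}\{X\}_{\lambda}=\sum_{\Delta\le2}a^{\Delta-2}\fp\int\{\Phi_{\Delta}[x]X\}\,d^{2}x+\{\xi_{a}X\}+o(1),$$
with one $\xi_{a}$ for all our configurations.

Choose a polynomial $\sum p_{i}t^{i}$ which equals $1$ at $t=1$ and vanishes at $t=2^{2-\Delta}$ for each of the finitely many dimensions $\Delta<2$ of $\HH$. Add the formulas for $2^{-i}a$ with the coefficients $p_{i}$. Only $\Phi=\Phi_{2}$ survives in the first sum. So, on our finite set of configurations, the difference between the derivative and the integral of $\Phi$ is a limit of local terms. The local terms form a linear subspace of a finite-dimensional space, so the limit is itself a local term.

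We have shown that a system of affine equations for $\xi$, one for each configuration, has all its finite subsystems solvable. The unknown lies in a product of finite-dimensional spaces, and each equation involves finitely many of them. Such a product is linearly compact, so the whole system is solvable.
\epfv

We write $\langle\cdots\rangle$ for normalized correlation functions on the plane.

\begin{theo}\label{marginal}
Let $Z_{\lambda}$ be an extensive family of conformal field theories. Then there are $\phi\in H^{1,1}$ and a linear map $\xi$ preserving each eigenspace of $D$ such that
\begin{align*}
\frac{d}{d\lambda}\Big|_{0}\big\langle O_{1,\lambda}[x_{1}]\cdots O_{n,\lambda}[x_{n}]\big\rangle_{\lambda}
&=\fp\int_{\C}\big\langle\phi[x]\,O_{1}[x_{1}]\cdots O_{n}[x_{n}]\big\rangle\,d^{2}x\\
&\quad+\sum_{j}\big\langle O_{1}[x_{1}]\cdots(\xi O_{j})[x_{j}]\cdots O_{n}[x_{n}]\big\rangle
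\end{align*}
for all eigenvectors $O_{j}$ of $D$ and all distinct dyadic points $x_{j}$. The formula extends to all points if its left-hand side is continuous in them. Hence, modulo changes of basis, the first variations of correlation functions along extensive families span a space of dimension at most $\dim H^{1,1}$.
\end{theo}
\pf
Let $\langle\cdots\rangle_{R}$ denote normalized correlation functions on the two sheets. Combining Proposition \ref{limit} for $X$ and for the empty configuration gives
$$\frac{d}{d\lambda}\Big|_{0}\langle X\rangle_{R,\lambda}=\fp\int_{\mathbb{T}}\big(\langle\Phi[x]X\rangle_{R}-\langle\Phi[x]\rangle_{R}\langle X\rangle_{R}\big)\,d^{2}x+\langle\xi X\rangle_{R}.$$
Let $R\to\infty$ through powers of $2$. The fields of $X$ define a vector $X_{\lambda}$ in a fixed disk. Up to a fixed rescaling, $\langle X\rangle_{R,\lambda}$ is the pairing of $R^{-D_{\lambda}}X_{\lambda}$ with a vector that does not depend on $R$. The operator $R^{-D_{\lambda}}$ minus the vacuum projection is a power of the differentiable operator $2^{-D_{\lambda}}$ minus that projection, which has norm less than $1$. So it tends to $0$ together with its derivative. The left-hand side therefore tends to the derivative of the correlation function on the plane.

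The vacuum component of $X$ cancels in the integrand, and the other components have dimension at least $3\delta$. By scaling, the integrand is $O(|x|^{-2-3\delta})$ for large $|x|$, uniformly in $R$. On the second sheet, one-point functions of fields of positive dimension tend to $0$. By dominated convergence we obtain the stated formula, with $\phi$ and $\xi(O)$ the components of $\Phi$ and the old $\xi(O)$ in $H\otimes\one$. So far $\phi$ is only known to have dimension $2$, and $\xi$ need not preserve dimensions.

Replace each $x_{j}$ by $2^{m}x_{j}$, and multiply by $2^{m\sum\Delta_{j}}$. The derivative and the integral become affine functions of $m$. The component of $\xi O_{j}$ of dimension $\Delta'$ is multiplied by $2^{m(\Delta_{j}-\Delta')}$. By linear independence of these functions of $m$, we may discard all components with $\Delta'\ne\Delta_{j}$.

Finally, average the formula over the four rotations $x\mapsto i^{m}x$. This replaces $\phi$ by its components on which $P$ is divisible by $4$. Since $|P|\le D=2$, only $P=0$ remains, and so $\phi\in H^{1,1}$. The term containing $\xi$ is removed by the change of basis $O\mapsto O-\lambda\xi O$, which gives the last assertion.
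\epfv

\end{document}
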